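\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\shock}{\Gamma_{\rm shock}}
\newcommand{\sonic}{\Gamma_{\rm sonic}}
\newcommand{\wall}{\Gamma_{\rm wedge}}
\newcommand{\tw}{\theta_{\rm w}}
\newcommand{\td}{\theta_{\rm d}}
\DeclareMathOperator{\dist}{dist}
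\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Prandtl--Meyer reflection in the velocity plane]{Prandtl--Meyer Reflection Configurations\\ and an Elliptic Problem in the Velocity Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35M12, 35R35, 35J70, 35L67, 76H05, 76L05}
\keywords{Prandtl--Meyer reflection, potential flow, transonic shock, sonic arc, detachment angle, Legendre transform, univalence}

\begin{abstract}
We study the self-similar potential flow that develops when a uniform supersonic stream meets a symmetric wedge. Bae, Chen, and Feldman proved that, for every wedge angle below the detachment angle, there is an admissible solution whose long-time limit is the steady weak shock. We give a short proof of this existence theorem from classical linear elliptic theory in the plane. The Legendre transform of the potential is obtained as a limit of solutions of uniformly elliptic equations in a fixed triangle of velocities. The shock appears as the curve across which the coefficients switch, and the sonic arcs correspond to two vertices of the triangle. No continuation in the parameters and no second-derivative estimates at the sonic arcs or corners are needed. The proof also covers the detachment angle itself.
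\end{abstract}

\maketitle

\section{Introduction}

A uniform supersonic stream that meets a wedge of half-angle $\tw$ can be turned by a straight shock attached to the vertex, as long as $\tw$ does not exceed the detachment angle $\td$. Below this angle there are two such shocks, one weak and one strong. Prandtl \cite{Prandtl} conjectured that the weak one is the one that occurs; see also Courant--Friedrichs \cite{CFr}. To test this, one starts the unsteady flow from the uniform stream and lets time tend to infinity. The flow is then self-similar. In the expected pattern, the Prandtl--Meyer reflection configuration, a curved shock joins the weak shock at the vertex to a straight shock parallel to the wedge. The equation is elliptic under the curved shock and degenerates on the sonic arcs at its two ends.

For potential flow, Elling--Liu \cite{EL2} constructed this pattern when the flow behind the weak shock is supersonic and a further geometric condition holds. Bae--Chen--Feldman \cite[Theorems 2.15 and 2.31]{BCF} removed both restrictions and obtained an admissible solution for every $\tw<\td$. Their proof follows the approach of Chen--Feldman \cite{CF1,CF2} to regular shock reflection. It requires weighted $C^{2,\alpha}$ estimates up to the sonic arcs and corners, with four separate regimes on the side of the vertex, an iteration set adapted to these estimates, and a Leray--Schauder degree argument. We know of no other proof of the full result.

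The aim of this paper is to prove the same theorem without that machinery. We use the velocity $p$, measured relative to the incoming gas, as the independent variable. The unknown is the Legendre transform $u(p)$ of the velocity potential. The velocities of the three uniform states span a triangle $T$, and the shock relations are encoded in one convex function $U(p)$. We solve, in the whole of $T$,
\[
\text{the potential flow equation where } u<U,\qquad u_{rr}=0\ \text{ where } u>U\qquad (r=|p|),
\]
with linear data on two sides of $T$ and a Neumann condition on the third. Both equations have the form $a^{ik}u_{ik}=0$, so they can be interpolated and made uniformly elliptic. The physical flow is recovered through the map $x=Du(p)$. In these variables, the monotonicity properties required of an admissible solution follow from $p\in T$. The $C^1$ matching across a sonic arc says that the arc corresponds to a single vertex of $T$.

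In \S\ref{sec:problem}, we state the problem and the theorem. In \S\ref{sec:approx}, we solve the regularized problem by one application of the Schauder fixed point theorem and prove four facts about its solutions:
\begin{itemize}
\item[(i)] $Du$ is one-to-one, by a count of nodal domains;
\item[(ii)] the shock strength has a positive lower bound, by a radial barrier;
\item[(iii)] $u$ lies above a cone at each of the two sonic vertices, by a second radial barrier;
\item[(iv)] the potential $p\cdot Du-u$ has a uniform modulus of continuity, by (i) and an area bound.
\end{itemize}
In \S\ref{sec:limit}, we pass to the limit and obtain the shock. In \S\ref{sec:sonic}, a length-area argument identifies the sonic arcs, and the maximum principle shows that the flow is pseudo-subsonic. We return to the physical plane in \S\ref{sec:proof}. Appendix \ref{app:shock} contains the algebra of the shock relations, and Appendix \ref{app:elliptic} states the linear theory that we use. No result of \cite{BCF,CF1,CF2,EL2} enters the proof.

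Several ingredients come from earlier work. The hodograph form of the self-similar equation goes back to Pogodin--Suchkov--Ianenko \cite{PSI}, and Li--Zheng \cite{LZ} used it for interacting rarefaction waves. Elling \cite{Bow} recently constructed steady bow shocks in the mass flux plane and proved univalence in order to return to physical variables. There the shock is a known arc of the shock polar and the equation is linear, whereas here the shock remains free and the equation remains nonlinear. Cutting off the ellipticity and removing the cutoff afterwards is a device used in \cite{CF1,CF2}, and the barrier in (iii) is dual to the quadratic barriers used there at sonic arcs. Proposition \ref{prop:ell} is a hodograph version of the ellipticity principle of Elling--Liu \cite{EL1} and of its counterparts on the shock in \cite{EL2,CF2}. The count in (i) follows the pattern of the Rad\'o--Kneser--Choquet theorem; see \cite{Al,Duren}. The barrier in (ii) is built from the Lorentzian catenoid, familiar from the theory of spacelike surfaces \cite{BS}. The new points are the formulation in the triangle and the capture of the shock by a switch of coefficients.

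Two remarks on scope are in order. First, the proof also works for $\tw=\td$, a case left open in \cite[Remark 2.32]{BCF}, and it shows directly that the constructed shock is strictly convex, as Chen--Feldman--Xiang \cite{CFX} proved for admissible solutions with $\tw<\td$. Second, the memoir contains a companion theorem \cite[Theorem 2.16]{BCF} on the optimal regularity of an arbitrary admissible solution. That separate statement is neither used nor reproved here.

\section{Mathematical Problem and Main Theorem}\label{sec:problem}

\subsection{Self-similar potential flow}
Fix $\gamma\ge1$. The enthalpy $h$ and the sound speed $c$ are given in terms of the density $\rho$ by
\[
h=\frac{\rho^{\gamma-1}-1}{\gamma-1}\quad(h=\ln\rho\ \text{ if }\gamma=1),\qquad c^2=\rho^{\gamma-1}=1+(\gamma-1)h .
\]
The incoming stream has density $1$ and velocity $(u_\infty,0)$ with $u_\infty>1$. In the self-similar variables $\xi$, the pseudo-potential $\varphi$ satisfies
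\begin{equation}\label{eq:phys}
{\rm div}(\rho D\varphi)+2\rho=0,\qquad h+\tfrac12|D\varphi|^2+\varphi=\tfrac12u_\infty^2
\end{equation}
in $\{\xi_2>\max(0,\xi_1\tan\tw)\}$. The incoming stream is $\varphi_\infty=u_\infty\xi_1-\frac12|\xi|^2$.

Let $x$ be the vector $\xi-(u_\infty,0)$ rotated clockwise by $\tw$, and put
\[
v=u_\infty\sin\tw,\qquad X=u_\infty\cos\tw,\qquad \phi=\varphi-\varphi_\infty .
\]
The vertex of the wedge becomes $P=(-X,v)$, the wedge boundary lies on $\{x_2=v\}$, and the flow domain is
$\Lambda=\{x_2>v,\ vx_1+Xx_2>0\}$. We have $D\varphi=D\phi-x$ and
\begin{equation}\label{eq:bern}
h=x\cdot D\phi-\phi-\tfrac12|D\phi|^2 .
\end{equation}
Since $Dh=D^2\phi\,(x-D\phi)$, equation \eqref{eq:phys} for a $C^2$ function is equivalent to
\begin{equation}\label{eq:phi}
c^2\Delta\phi-D^2\phi[z,z]=0,\qquad z=x-D\phi .
\end{equation}
It is elliptic exactly when the pseudo-Mach number $M=|z|/c$ is less than $1$. The Rankine--Hugoniot conditions on a shock say that $\phi$ and the normal component of $\rho D\varphi$ are continuous. The entropy condition says that the density is larger downstream.

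\subsection{Straight shocks and sonic arcs}
Consider a shock with the incoming state $\phi=0$ upstream and density $\rho>1$ downstream. Let $\Sigma$ and $m$ be the normal pseudo-speeds upstream and downstream, and let $r$ be the size of the velocity jump. Write $H$ and $\bar c$ for the downstream enthalpy and sound speed. The shock relations are
\begin{equation}\label{eq:RH}
\Sigma=\rho m,\qquad \Sigma^2-m^2=2H,\qquad r=\Sigma-m .
\end{equation}
The following elementary lemma is proved in Appendix \ref{app:shock}.

\begin{lemma}\label{lem:shock}
Relations \eqref{eq:RH} determine $\rho,\Sigma,m,H,\bar c$ as smooth functions of $r\in(0,\infty)$, and
\begin{itemize}
\item[(a)] $\Sigma(0+)=1$, $\Sigma'>0$, and $(\Sigma/r)'<0$;
\item[(b)] $0<m<\bar c$ and $0<mH'<\bar c^{\,2}$;
\item[(c)] the function $U(p):=|p|\,\Sigma(|p|)=H(|p|)+\frac12|p|^2$ is strictly convex on $\R^2$.
\end{itemize}
\end{lemma}

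Thus, for each $p\neq0$, the uniform state $\phi=p\cdot x-U(p)$ is joined to the incoming state by the straight shock $\{p\cdot x=U(p)\}$. This state slips along the wedge if $p_2=v$, and the shock is steady if it passes through $P$. Steady attached shocks therefore correspond to the zeros of
\[
g(t)=U(t,v)-P\cdot(t,v).
\]
This function is strictly convex, and it is positive for $t\ge0$ because $U(p)>|p|^2$. The condition $\tw\le\td$ means that $g$ has a zero. There are two zeros if $\tw<\td$, and they merge at $\td$. The weak shock, which has the smaller velocity jump, is given by the largest zero $t=-a<0$. Hence
\begin{equation}\label{eq:weak}
g(-a)=0,\qquad g>0\ \text{ and }\ g'>0\quad\text{on }(-a,0).
\end{equation}
From $aX+v^2=U(-a,v)>a^2+v^2$ we also get $a<X$.

The states behind the weak oblique shock and behind the shock parallel to the wedge are labeled $\cO$ and $\cN$. Put $e(\theta)=(-\sin\theta,\cos\theta)$, $\beta=\arctan(a/v)$, and
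\[
p^\cO=(-a,v),\qquad p^\cN=(0,v),\qquad \theta_\cO=\beta,\qquad\theta_\cN=0 .
\]
Throughout, $j$ ranges over $\{\cO,\cN\}$. Let $\sigma_j,m_j,c_j$ be the values of $\Sigma,m,\bar c$ at $r=|p^j|$, and define
\[
\phi^j(x)=p^j\cdot x-U(p^j),\qquad S^j=\{\phi^j=0\}=\{x\cdot e(\theta_j)=\sigma_j\},\qquad B^j=\{|x-p^j|<c_j\}.
\]
So $S^j$ is the straight shock of state $j$, and $\partial B^j$ is its sonic circle. The region between the wedge and the two straight shocks is
\[
\cD=\{x_2>v,\ \phi^\cO<0,\ \phi^\cN<0\}\subset\{x_1>-X,\ v<x_2<\sigma_\cN\}.
\]
The foot of the perpendicular from $p^j$ to $S^j$ is $F^j=\sigma_je(\theta_j)=p^j+m_je(\theta_j)$. Since $\Sigma/r$ decreases and $r\Sigma$ increases, we have $\phi^\cN(F^\cO)<0$ and $\phi^\cO(F^\cN)<0$. Together with $m_j<c_j$, this gives
\begin{equation}\label{eq:foot}
[p^j,F^j]\subset\ol\cD\cap B^j .
\end{equation}
The segment $[p^j,F^j]$ cuts off a closed end $Z^j$ of $\ol\cD$. Here $Z^\cO$ is the right triangle with vertices $P,p^\cO,F^\cO$, and $Z^\cN$ is the half-strip $\ol\cD\cap\{x_1\ge0\}$.

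The sonic arcs and the uniform pseudo-supersonic regions are
\[
\sonic^j=Z^j\cap\partial B^j,\qquad \Omega^j=\text{the interior of } Z^j\setminus B^j ,
\]
with one exception. If $P\in\ol{B^\cO}$, that is, if the steady flow behind the weak shock is sonic or subsonic, then $\Omega^\cO$ is empty and we set $\sonic^\cO=\{P\}$. Let $P_1\in S^\cO$ and $P_4\in\{x_2=v\}$ be the endpoints of $\sonic^\cO$, and let $P_2\in S^\cN$ and $P_3\in\{x_2=v\}$ be those of $\sonic^\cN$. In the exceptional case, $P_1=P_4=P$. We write $\sonic=\sonic^\cO\cup\sonic^\cN$ and denote by $\wall$ the open segment from $P_4$ to $P_3$; see Fig.~\ref{fig}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.05,font=\small]
\draw (-4.2,0)--(2.6,0);
\draw[thick] (-4.2,0)--(-2.7,0.6) .. controls (-1.6,1.04) and (-0.5,1.3) .. (0.9,1.3)--(2.6,1.3);
\draw[dashed] (-2.8,0) to[bend left=10] (-2.7,0.6);
\draw[dashed] (0.9,1.3) to[bend left=27] (1.58,0);
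\node[below] at (-4.2,0) {$P$};
\node[below] at (-2.8,0) {$P_4$};
\node[below] at (1.58,0) {$P_3$};
\node[above] at (-2.7,0.6) {$P_1$};
\node[above] at (0.9,1.3) {$P_2$};
\node[above] at (-0.9,1.17) {$\shock$};
\node[below] at (-0.6,0) {$\wall$};
\node[above] at (-3.6,0.27) {$S^\cO$};
\node[above] at (2.1,1.3) {$S^\cN$};
\node at (-0.5,0.55) {$\Omega$};
\node at (2.1,0.65) {$\Omega^\cN$};
\begin{scope}[shift={(6.4,-0.6)}]
\draw (0,0)--(0,2.3)--(-2.1,2.3)--cycle;
\draw[thick] (-2.1,2.3) .. controls (-1.2,1.55) and (-0.6,1.45) .. (0,2.3);
\node[right] at (0,0) {$0$};
\node[right] at (0,2.3) {$p^\cN$};
\node[left] at (-2.1,2.3) {$p^\cO$};
\node[above] at (-1.05,2.3) {$W$};
\node at (-0.95,2.02) {$G$};
\node at (-0.7,1.45) {$\cF$};
\end{scope}
\end{tikzpicture}
\caption{A sketch of the $x$-plane when $P\notin\ol{B^\cO}$ (left) and of the velocity triangle (right). The map $Du$ takes $G$, $W$, $\cF$ to $\Omega$, $\wall$, $\shock$.}
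\label{fig}
\end{figure}

\subsection{Main theorem}
The following are \cite[Problem 2.9 and Definition 2.14]{BCF} in the present variables, with the two cases of the definition stated together.

\begin{problem}\label{prob}
Find a locally Lipschitz function $\phi$ on $\ol\Lambda$, with density $\rho>0$ given by \eqref{eq:bern}, such that
\begin{itemize}
\item[(i)] $\int_\Lambda\rho\,\big((D\phi-x)\cdot D\eta-2\eta\big)\,dx=0$ for all $\eta\in C_c^\infty(\R^2)$;
\item[(ii)] $\phi\to0$ at infinity on each ray from $P$ in $\ol\Lambda$ other than the wedge boundary;
\item[(iii)] the mean of $|D\phi-D\min\{0,\phi^\cO\}|$ over $\Lambda\cap\{|x-P|<t\}$ tends to $0$ as $t\to0$.
\end{itemize}
\end{problem}

Condition (i) contains the equation and the slip condition, (ii) is the initial condition, and (iii) says that the unsteady flow converges to the steady weak shock for large time.

\begin{definition}\label{def}
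A solution $\phi$ of Problem \ref{prob} is \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(i)] There is an open $C^2$ arc $\shock\subset\Lambda\cap\{|x|>1\}$ from $P_1$ to $P_2$. Together with $[P,P_1]$ and the closed half-line of $S^\cN$ to the right of $P_2$, it forms a $C^1$ curve $\Gamma$. Together with $\sonic$ and $\wall$, it forms a simple closed curve, whose interior is denoted by $\Omega$.
\item[(ii)] $\phi$ is $C^1$ in $\ol\Lambda\setminus\Gamma$, and $\phi\in C^3(\Omega)\cap C^2(\ol\Omega\setminus\sonic)\cap C^1(\ol\Omega)$. It equals $\phi^j$ in $\Omega^j$ and $0$ above $\Gamma$, and $(\phi,D\phi)=(\phi^j,p^j)$ on $\sonic^j$ as limits from $\Omega$. It satisfies \eqref{eq:phi} in $\Omega$, the slip condition $\phi_{x_2}=v$ on $\wall$, and the Rankine--Hugoniot conditions on $\shock$.
\item[(iii)] $M<1$ in $\ol\Omega\setminus\sonic$.
\item[(iv)] $\max\{\phi^\cO,\phi^\cN\}\le\phi\le0$ in $\Omega$.
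\item[(v)] $D\phi\cdot(\cos\beta,\sin\beta)\ge0$ and $\phi_{x_1}\le0$ in $\Omega$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm}
For all $\gamma\ge1$, $u_\infty>1$, and $0<\tw\le\td$, Problem {\rm\ref{prob}} has an admissible solution. For this solution, $\phi\in C^\infty(\ol\Omega\setminus\sonic)$, the map $D\phi$ is one-to-one in $\Omega$, and $\shock$ is the graph of a smooth function of $x_1$ with negative second derivative.
\end{theorem}

\subsection{Change to the velocity variables}
Suppose that $x=Du(p)$ is a diffeomorphism. Define $\phi(x)=\Phi(p)$, where
\begin{equation}\label{eq:Phi}
\Phi=p\cdot Du-u,\qquad\text{so that}\qquad D\Phi=D^2u\,p,\qquad \partial_r(u/r)=\Phi/r^2 .
\end{equation}
Here and below, $p=re(\theta)$. Then $D\phi=p$ and $D^2\phi=(D^2u)^{-1}$. Therefore \eqref{eq:bern} and \eqref{eq:phi} become
\begin{equation}\label{eq:hodo}
h=u-\tfrac12|p|^2,\qquad z=Du-p=Dh,\qquad \Big(I-\frac{z^\perp\otimes z^\perp}{c^2}\Big):D^2u=0 .
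\end{equation}
The Rankine--Hugoniot conditions become $u=U$ and $\Phi=0$. The second of these allows $u$ to be continued towards $p=0$, in a $C^1$ way, as a function homogeneous of degree one. This motivates the equation $u_{rr}=0$ in $\{u>U\}$.

\section{Uniform Estimates of Approximate Solutions}\label{sec:approx}

Unless stated otherwise, $C$ denotes positive constants that depend only on $(\gamma,u_\infty,\tw)$. Subscripts on functions denote derivatives.

\subsection{The approximate problem}
Let $T$ be the open triangle with vertices $0,p^\cO,p^\cN$, and let $L=|p^\cO|$ be its diameter. Denote by $W$ its open top side and put $V=[0,p^\cO]\cup[0,p^\cN]$. Let
\[
b(p)=\delta\,|p-p^\cO|^2|p-p^\cN|^2 .
\]
The constant $\delta>0$ is small enough that $b\le\frac12$ in $T$. It will be reduced twice more, in Lemma \ref{lem:cone} and Proposition \ref{prop:ell}, each time depending only on $(\gamma,u_\infty,\tw)$. With $z=Du-p$, $c^2=1+(\gamma-1)(u-\frac12|p|^2)_+$, and $M=|z|/c$, define
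\begin{equation}\label{eq:A}
A=I-\frac{z^\perp\otimes z^\perp}{\max\{c^2,\ |z|^2/(1-b)\}} .
\end{equation}
Its eigenvalues are $1$ in the direction $z$ and $\max\{1-M^2,b\}$ in the direction $z^\perp$. For $0<\eps\le\frac12$, put
\[
A^\eps=\eps I+(1-\chi)A+\chi\,p\otimes p,\qquad
\chi=\min\Big\{1,\ \frac{(u-U(p))_+}{\eps},\ \frac{v-p_2}{\eps}\Big\}.
\]
This matrix is a locally Lipschitz function of $(p,u,Du)$, and $\eps I\le A^\eps\le CI$. Consider the problem
\begin{equation}\label{eq:approx}
A^\eps:D^2u=0\ \text{ in }T\cup W,\qquad u_2=v\ \text{ on }W,\qquad u=\sigma_j|p|\ \text{ on }[0,p^j].
\end{equation}
Note that $u(p^j)=U(p^j)$. Let $T^*$ be the open triangle formed by $T$, $W$, and the mirror image of $T$ in $W$. Call $w$ \emph{symmetric} if $w-vp_2$ is even with respect to $W$.

\begin{lemma}\label{lem:exist}
Problem \eqref{eq:approx} has a solution $u^\eps$ whose symmetric extension belongs to $C(\ol{T^*})\cap C^2(T^*)$ and solves in $T^*$ an elliptic equation $a^{ik}u_{ik}=0$ with locally Lipschitz coefficients.
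\end{lemma}

\begin{proof}
Given a symmetric $w\in C^{1,\alpha}_{\rm loc}(T^*)$, extend the matrix $A^\eps(p,w,Dw)$ from $T\cup W$ to $T^*$, evenly on the diagonal and oddly off it. On $W$ we have $\chi=0$ and $z\cdot(0,1)=0$, so the matrix is diagonal there, and the extension is locally H\"older continuous. Let $\hat w$ solve the linear Dirichlet problem in $T^*$ with these coefficients and with the symmetric extension of the data on $V$. By uniqueness, $\hat w$ is symmetric.

By Theorem \ref{B:dir}, $\hat w$ satisfies interior $C^{1,\alpha}$ bounds whose exponent and constants do not depend on $w$. The symmetric functions satisfying these bounds form a convex compact subset of the Fr\'echet space $C^1(T^*)$, and $w\mapsto\hat w$ maps this set into itself. The images are locally bounded in $C^{2,\alpha}$ and equicontinuous at $\partial T^*$, so uniqueness shows that the map is continuous. The Schauder--Tychonoff theorem gives a fixed point. It is $C^2$, so its coefficients are locally Lipschitz.
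\end{proof}

In the rest of this section, $u=u^\eps$, and $\Phi=\Phi^\eps$ is given by \eqref{eq:Phi}.

\subsection{Univalence of the gradient}
The next lemma uses only ellipticity and the boundary conditions.

\begin{lemma}\label{lem:saddle}
The function $u=u^\eps$ has the following properties.
\begin{itemize}
\item[(a)] $Du\in\cD$ and $\phi^j(Du)<\Phi<0$ in $T$.
\item[(b)] For each $p^*\in T$, there is a path in $\ol T$ from $0$ to $W$ on which $u$ does not exceed its tangent plane at $p^*$.
\item[(c)] $Du$ is one-to-one in $T^*$, $\det D^2u<0$ in $T^*$, and $u_{11}>0$ on $W$.
\end{itemize}
\end{lemma}

\begin{proof}
We proceed in three steps.

\smallskip
\textbf{1.} Fix $p^*\in T$, put $x=Du(p^*)$, and subtract the tangent plane:
\[
f(p)=u(p)-x\cdot p+\Phi(p^*),\qquad f(0)=\Phi(p^*),\qquad f(p^j)=\Phi(p^*)-\phi^j(x).
\]
The function $u$ is not affine, since $\sigma_\cN\ne v$. By Theorem \ref{B:HW}, $f$ vanishes at $p^*$ to a finite order $d\ge2$, and there are $2d$ short segments issuing from $p^*$ on which $f$ has alternating signs.

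Call a component of $\{f\neq0\}$ in $\ol T$ a nodal domain. Two points of a nodal domain can be joined within it by an arc that lies in $T$ except for its endpoints. The $2d$ segments lie in distinct nodal domains. Otherwise two of them could be completed to a simple closed curve in $T$ on which $f$ does not change sign and which encloses a segment of the opposite sign, contrary to the maximum principle. By the strong maximum principle, the maximum of $|f|$ over a nodal domain is attained only on $\partial T$.

\smallskip
\textbf{2.} Suppose that $x_2\ge v$. Then $f_2\le0$ on $W$, so by Hopf's lemma the maximum over a positive nodal domain is attained on $V$. Thus $V\cap\{f>0\}$ has at least $d$ components. But $f$ is affine on each of the two segments of $V$. This forces $d=2$ and $f(0)\le0<f(p^j)$ for both $j$, and the two positive segments are connected to $p^\cO$ and $p^\cN$, respectively. If $x_2\le v$, the same argument for $-f$ gives $f(p^\cN)<0\le f(0)$, whereas $f(p^\cN)-f(0)=v(\sigma_\cN-x_2)>0$. Hence $x_2>v$.

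We obtain a cross-cut $\ell^+(p^*)$ of $T$ from $p^\cO$ through $p^*$ to $p^\cN$, on which $f>0$ except at $p^*$. The two negative segments lie on opposite sides of it, so one of their nodal domains reaches $W$ and the other reaches $V$. The latter contains $0$, because $f$ is affine on $[0,p^j]$ and $f(p^j)>0$. This gives a path $\ell^-(p^*)$ from $0$ through $p^*$ to $W$, on which $f<0$ except at $p^*$. Assertions (a) and (b) follow. Since $d=2$, we have $D^2u(p^*)\neq0$, and hence $\det D^2u(p^*)<0$ by \eqref{eq:alg}.

\smallskip
\textbf{3.} Suppose that $Du(p')=x$ with $p'\in T$. After interchanging $p^*$ and $p'$ if necessary, we may assume that $f(p')\ge0$. On $\ell^+(p')$ we have $f>f(p')\ge0$ except at $p'$. The paths $\ell^+(p')$ and $\ell^-(p^*)$ must meet, and this is possible only if $p'=p^*$. So $Du$ is one-to-one in $T$.

At a point of $W$, let $Q$ be the polynomial of degree $d\ge2$ given by Theorem \ref{B:HW}. Since $u_2>v$ in $T$, its derivative $Q_2$ has one sign in a half-plane. Up to a linear change of variables, $Q_2$ is a nonzero homogeneous harmonic polynomial of degree $d-1$. Hence $d=2$ and $\det D^2u<0$. As $u_{12}=0$ and $u_{22}\le0$ on $W$, we get $u_{11}>0$. Finally, $Du$ maps $T$, $W$, and the mirror image of $T$ injectively into $\{x_2>v\}$, $\{x_2=v\}$, and $\{x_2<v\}$, respectively. This proves (c).
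\end{proof}

By (a), $u_1>-X$. Integrating from the sides $[0,p^\cO]$, where $u=P\cdot p$, and $[0,p^\cN]$, we find that
\begin{equation}\label{eq:C0}
|p|^2\le P\cdot p\le u^\eps\le\sigma_\cN p_2-Xp_1\qquad\text{in }\ol T .
\end{equation}
The first inequality holds because $-X<p_1\le0\le p_2\le v$. The inequality $\phi^\cN(Du)<\Phi$ reads $|p_1|u_1+(v-p_2)u_2<U(p^\cN)-u$. Therefore
\begin{equation}\label{eq:C1}
|Du^\eps|\le C/|p_1|\qquad\text{in }T .
\end{equation}

\subsection{A positive lower bound for the shock strength}
In the next two lemmas we compare $u$ with an explicit function $\ul u$. Suppose that the minimum of $u-\ul u$ over a disc or a half-disc is attained at its center, and that $Du=D\ul u$ there. Then $D^2u\ge D^2\ul u$ at that point, and consequently
\begin{equation}\label{eq:touch}
A^\eps(p,u,Du):D^2\ul u\le0 .
\end{equation}

\begin{lemma}\label{lem:strength}
There are $r_0>0$ and $\sigma_*>1$, independent of $\eps$ and $\delta$, such that $u^\eps\ge\sigma_*|p|$ in $\ol T\cap\{|p|\le r_0\}$.
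\end{lemma}

\begin{proof}
The function $Y_0(r)=k/\sqrt{k^2+r^2}$ satisfies $rY_0'+(1-Y_0^2)Y_0=0$. Choose $k>0$ with $Y_0(v)<v/2$, and then $r_0\in(0,v/2)$ with $Y_0(r_0)+r_0>1$. Set
\[
\sigma_*=\min\{\Sigma(r_0),\,Y_0(r_0)+r_0\},\qquad Y=\min\{\sigma_*,\,Y_0+r_0\},\qquad \ul u(p)=\int_0^{|p|}Y(r)\,dr .
\]
Then $Y=\sigma_*$ on $[0,r_0]$ and $Y<v$ on $[v,\infty)$. On $V$ we have $\ul u\le\sigma_*|p|\le u$. It suffices to exclude a negative minimum of $u-\ul u$ at a point $p=re$ of $T\cup W$.

On $W$ we have $r\ge v$, so $(u-\ul u)_2\ge v-Y>0$, and the minimum is not there. In $T$ we have $Du=Y(r)e$ at the minimum. Hence $Y(r)\ge u_2>v$, so $r<v$ and $z=(Y-r)e$ is a positive multiple of $e$. If $Y_0(r)+r_0>\sigma_*$, then $Y$ is constant near $r$ and $A^\eps:D^2\ul u\ge\eps Y/r>0$, contrary to \eqref{eq:touch}.

Otherwise $r\ge r_0$ and $Y=Y_0+r_0$ on $[r,\infty)$, and we apply \eqref{eq:touch} in a half-disc outside the circle of radius $r$. At $p$ we have $u<\sigma_*r\le U$, so $\chi=0$. Also $M\le Y-r\le Y_0$, because $c\ge1$. Thus
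\[
A^\eps:D^2\ul u\ge(1+\eps)Y_0'+(\eps+1-Y_0^2)\frac Yr>(1+\eps)\Big(Y_0'+(1-Y_0^2)\frac{Y_0}r\Big)=0,
\]
again contrary to \eqref{eq:touch}.
\end{proof}

\subsection{A lower bound at the vertices $p^\cO$ and $p^\cN$}

\begin{lemma}\label{lem:cone}
If $\delta$ is small, then
\begin{equation}\label{eq:cone}
u^\eps(p)\ge U(p^j)+p^j\cdot(p-p^j)-c_j\big(|p-p^j|+2L\eps\big)\qquad\text{in }\ol T .
\end{equation}
\end{lemma}

\begin{proof}
Write $p=p^j+t\omega$ with $|\omega|=1$ and $0\le t\le L$, and abbreviate $e=e(\theta_j)$ and $H'=H'(|p^j|)$. By Lemma \ref{lem:shock}(b), we can fix $k\in(0,1)$ so that $\hat c=c_j-kL$ satisfies $\hat c>m_j$ and $\hat c^{\,2}>m_jH'$. Put
\[
\zeta(t)=c_j(L/t)^\eps-kt\ge\hat c,\qquad \ul u(p)=U(p^j)+t\,p^j\cdot\omega-\int_0^t\zeta .
\]
By Young's inequality, $\int_0^t\zeta\le c_jL^\eps t^{1-\eps}/(1-\eps)\le c_j(t+2L\eps)$. So it suffices to prove that $u\ge\ul u$.

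Since $F^j\cdot p^j=U(p^j)$ and $|F^j-p^j|=m_j<\hat c$, we have $\ul u\le F^j\cdot p$ in $\ol T$. Since $F^j\in\ol\cD$, we have $F^j\cdot p\le u$ on $V$. Suppose then that $u-\ul u$ has a negative minimum at $p\in T\cup W$. Both functions have $p_2$-derivative $v$ on $W$, so in either case $Du=D\ul u=p^j-\zeta\omega$ at $p$, and \eqref{eq:touch} holds.

We first show that $\chi=0$ at $p$. From $Du\in\ol\cD$ we get $Du\cdot e\le\sigma_j$, that is, $\omega\cdot e\ge-m_j/\zeta\ge-m_j/\hat c$. As $U$ is convex and $DU(p^j)=p^j+H'e$,
\[
U(p)-\ul u(p)\ge t\,(H'\omega\cdot e+\hat c)\ge t\,(\hat c-m_jH'/\hat c)>0 .
\]
Hence $u<U$ and $\chi=0$.

Next, $u-\frac12|p|^2<\ul u-\frac12|p|^2<H(|p^j|)$, so $c\le c_j$. On the other hand, $z=-(\zeta+t)\omega$ has length at least $c_j$. Therefore $A=\omega\otimes\omega+b\,\omega^\perp\otimes\omega^\perp$. Using $-\zeta'\ge\eps\zeta/t+k$, $b\le\delta L^2t^2$, and $\zeta\le c_jL/t$, we obtain
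\[
A^\eps:D^2\ul u=-(1+\eps)\zeta'-(\eps+b)\frac\zeta t\ge k-\frac{b\zeta}t\ge k-\delta c_jL^3 .
\]
For small $\delta$, this contradicts \eqref{eq:touch}.
\end{proof}

\begin{corollary}\label{cor:super}
If $p^*\in T$ and $x=Du^\eps(p^*)\in Z^j\setminus B^j$, then $\Phi^\eps(p^*)-\phi^j(x)\le2c_jL\eps$.
\end{corollary}

\begin{proof}
The angles of $Z^j$ and $T$ at $p^j$ are vertically opposite. Hence the ray from $p^j$ in the direction $\omega=(p^j-x)/|p^j-x|$ crosses $\ol T$ to the opposite side. It must meet the path of Lemma \ref{lem:saddle}(b), say at $p=p^j+t\omega$. By \eqref{eq:cone},
\[
0\ge u(p)-x\cdot p+\Phi(p^*)\ge\Phi(p^*)-\phi^j(x)+t\,(|x-p^j|-c_j)-2c_jL\eps . \qedhere
\]
\end{proof}

\subsection{Equicontinuity of the potential}
The ellipticity of $A^\eps$ is lost in $\{u>U\}$ as $\eps\to0$, but not in the radial direction. This is enough to control $\Phi^\eps$.

\begin{lemma}\label{lem:equi}
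On each compact set $K\subset T\cup W$, the functions $\Phi^\eps$ are bounded and equicontinuous, and $\int_K|D\Phi^\eps|^2$ is bounded independently of $\eps$.
\end{lemma}

\begin{proof}
Boundedness follows from \eqref{eq:C0} and \eqref{eq:C1}. Since $A\ge bI$, we have $A^\eps\ge\lambda\,p\otimes p$ on $K$ for some $\lambda>0$ independent of $\eps$. By \eqref{eq:Phi}, \eqref{eq:alg}, and the injectivity of $Du$,
\[
\lambda\int_K|D\Phi|^2\,dp\le C\int_K|\det D^2u|\,dp=C\,|Du(K)| .
\]
The area on the right is bounded by \eqref{eq:C1}.

Equicontinuity follows by the Courant--Lebesgue argument. The function $\Phi$ has no local extremum in $T\cup W$, because $D\Phi\ne0$ in $T$ and $\Phi_1=p_1u_{11}\ne0$ on $W$. Let $t_0=\frac12\dist(K,V)$, and let $E_t$ be the intersection of $\ol T$ with the closed disc of radius $t\le t_0$ about a given point of $K$. The oscillation of $\Phi$ over $E_t$ equals its oscillation over the circular arc of $\partial E_t$. Its square is therefore at most $2\pi t$ times the integral of $|D\Phi|^2$ over this arc. Dividing by $t$ and integrating, we get
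\[
\big(\osc_{E_t}\Phi\big)^2\,\ln\frac{t_0}t\le2\pi\int_{E_{t_0}}|D\Phi|^2\,dp . \qedhere
\]
\end{proof}

\section{The Limit Solution and Its Free Boundary}\label{sec:limit}

By \eqref{eq:C0}, \eqref{eq:C1}, and Lemma \ref{lem:equi}, there is a sequence $\eps\to0$ along which $u^\eps\to u$ locally uniformly in $\ol T\cap\{p_1<0\}$ and $\Phi^\eps\to\Phi$ locally uniformly in $T\cup W$. From now on, $u$ and $\Phi$ denote these limits. The function $u$ is locally Lipschitz, and $\Phi\in C(T\cup W)\cap W^{1,2}_{\rm loc}(T)$. Moreover, $u$ is $C^1$ along rays and along $W$, with
\begin{equation}\label{eq:limit}
\partial_r(u/r)=\Phi/r^2\le0\ \text{ in }T,\qquad p_1u_1+v^2-u=\Phi\ \text{ on }W .
\end{equation}
By \eqref{eq:cone}, $u\ge\sigma_\cN p_2+c_\cN p_1$ on $W$, and hence in $T$, because $u/r$ is nonincreasing. Together with \eqref{eq:C0}, this shows that $u$ extends continuously to $\ol T$ and takes the prescribed values on $V$.

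\subsection{Location of the free boundary}

\begin{lemma}\label{lem:fb}
There are a constant $r_*>0$, independent of $\delta$, and a locally Lipschitz function $R$ on $(0,\beta)$ such that
\begin{equation}\label{eq:R}
R(\theta)\ge r_*,\qquad 0<\frac v{\cos\theta}-R(\theta)\le C|\theta-\theta_j|\quad\text{for both }j,
\end{equation}
and, in $T\cup W$, the sign of $U-u$ is that of $r-R(\theta)$. Moreover, $\Phi=0$ where $r\le R(\theta)$.
\end{lemma}

\begin{proof}
We proceed in three steps.

\smallskip
\textbf{1.} On each ray, $(u-U)/r=u/r-\Sigma(r)$ is strictly decreasing. By Lemma \ref{lem:strength}, it is positive for $r<r_*$, where $r_*\le r_0$ is defined by $\Sigma(r_*)=\sigma_*$. On a compact subset of $T\cap\{u>U\}$ we have $\chi=1$ for small $\eps$, and \eqref{eq:approx} reads $p\cdot D\Phi^\eps=-\eps\Delta u^\eps$. The right-hand side tends to $0$ in the sense of distributions. Thus $\Phi$ is constant on each ray of $\{u>U\}$. The constant is $0$ by \eqref{eq:limit}, since $u/r$ is bounded as $r\to0$ by \eqref{eq:C0}. By continuity, $\Phi=0$ at every point of $T\cup W$ where $u\ge U$.

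\smallskip
\textbf{2.} We claim that $u<U$ on $W$. The function $f(t)=(u-U)(t,v)/|t|$ is continuous on $[-a,0)$ and vanishes at $-a$. By \eqref{eq:limit} and the definition of $g$,
\[
t^2f'(t)=tg'(t)-g(t)-\Phi(t,v)\qquad\text{for }-a<t<0 .
\]
By Step 1 and \eqref{eq:weak}, $f'<0$ wherever $f\ge0$. If $f(t)\ge0$ for some $t>-a$, then $f$ has a positive interior maximum on $[-a,t]$, which is impossible.

\smallskip
\textbf{3.} Hence $u-U$ has exactly one zero $R(\theta)\in[r_*,v/\cos\theta)$ on each ray, and by Step 1,
\[
\Sigma(R(\theta))=u(r_*e(\theta))/r_* .
\]
Since $\Sigma'\ge1/C$ on $[r_*,L]$, the function $R$ is locally Lipschitz. The bounds $u\ge P\cdot p$ and $u\ge\sigma_\cN p_2+c_\cN p_1$ give $\Sigma(R(\theta))\ge\sigma_j-C|\theta-\theta_j|$. So $R(\theta)\ge|p^j|-C|\theta-\theta_j|$, and \eqref{eq:R} follows because $|p^j|=v/\cos\theta_j$.
\end{proof}

\begin{remark}
Step 2 is the only place where we use that the shock at the vertex is the weak one. It does not require $g'(-a)>0$, and this is why $\tw=\td$ is allowed.
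\end{remark}

Define
\[
G=\{re(\theta):0<\theta<\beta,\ R(\theta)<r<v/\cos\theta\},\qquad \cF=\{R(\theta)e(\theta):0<\theta<\beta\}.
\]
By \eqref{eq:R}, $\partial G=W\cup\cF\cup\{p^\cO,p^\cN\}$. Let $G^*$ be the domain formed by $G$, $W$, and the mirror image of $G$, and extend $u$ symmetrically. Then $h=u-\frac12|p|^2$ and $b$ are even, so \eqref{eq:A} is consistent with the reflection used in Lemma \ref{lem:exist}. By \eqref{eq:C0}, $h>0$ in $\ol{G^*}$, so the positive part in the definition of $c$ can be dropped.

\begin{lemma}\label{lem:inside}
The function $u$ belongs to $C^{2}(G^*)$ and satisfies $A:D^2u=0$ there. The map $Du$ is one-to-one in $G^*$, with $\det D^2u<0$. On $W$ we have $u_2=v$ and $u_{11}>0$. The open set $\Omega:=Du(G)$ satisfies
\begin{equation}\label{eq:Omega}
\Omega\subset\cD,\qquad\Omega\cap Z^j\subset\ol{B^j},\qquad\text{and}\qquad\phi^j(Du)<\Phi<0\ \text{ in }G .
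\end{equation}
In particular, $|Du|\le C$ in $G$, with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
On a compact subset of $G^*$, the coefficient matrix for $u^\eps$ is $\eps I+A\ge bI$ when $\eps$ is small. Theorem \ref{B:dir} gives uniform $C^{1,\alpha}$ and then $C^{2,\alpha}$ bounds. So $u^\eps\to u$ in $C^2_{\rm loc}(G^*)$, and $A:D^2u=0$ with locally Lipschitz coefficients. The function $u$ is not affine in $G^*$. Otherwise $\Phi=0$ on $\cF$ and $u_2=v$ would give $u(p^\cN)=v^2<U(p^\cN)$.

By Theorem \ref{B:HW}, for each $x$ the zeros of $Du-x$ are isolated, and each has index $1-d\le-1$. Surround finitely many of them by small disjoint discs. For small $\eps$, the sum of their indices equals the degree of $Du^\eps-x$ on these discs, which is $0$ or $-1$ by Lemma \ref{lem:saddle}(c). So there is at most one zero, and $d=2$ there. Thus $Du$ is one-to-one and $\det D^2u<0$. On $W$ we have $u_{11}\ge0$ and $u_{12}=0$, whence $u_{11}>0$.

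The inequalities of Lemma \ref{lem:saddle}(a) pass to the limit. They remain strict in $G$, because $Du$ is an open map and the gradients $D^2u\,p$ of $\Phi$ and $D^2u\,(p-p^j)$ of $\Phi-\phi^j(Du)$ do not vanish. Finally, if $\Omega$ met $Z^j\setminus\ol{B^j}$, it would contain an interior point $Du(p^*)$ of that set. Corollary \ref{cor:super} would then give $\Phi\le\phi^j(Du)$ at $p^*$, a contradiction.
\end{proof}

\subsection{Regularity of the free boundary}
Derivatives on $\cF$ are always taken from $G$.

\begin{lemma}\label{lem:reg}
The curve $\cF$ is $C^2$, $u\in C^2(G\cup\cF)$, and $\det D^2u<0$ on $\cF$. The curve $x(\theta)=Du(R(\theta)e(\theta))$ satisfies
\begin{equation}\label{eq:curve}
x(\theta)\cdot e(\theta)=\Sigma(R(\theta)),\qquad x'(\theta)=-\varkappa(\theta)(\cos\theta,\sin\theta)\quad\text{with }\varkappa>0 .
\end{equation}
If $M^2\le1-b$ in $G$, then $\cF$ is $C^\infty$ and $u\in C^\infty(G^*\cup\cF)$.
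\end{lemma}

\begin{proof}
We work near a point of $\cF$, and constants may depend on this point and on $\delta$.

\smallskip
\textbf{1.} The projective change of variables $y=(p_1/p_2,1/p_2)$, $\tilde u=u/p_2$ turns the rays into vertical lines and $\cF$ into a Lipschitz graph. Direct differentiation gives
\[
\tilde u_1=u_1,\qquad w:=\tilde u_2=-\Phi,\qquad D^2\tilde u=y_2\,J^\top D^2u\,J,\quad J=\partial p/\partial y .
\]
So $\tilde u$ solves in $G$ a uniformly elliptic equation
\begin{equation}\label{eq:tilde}
\tilde u_{11}+2\tilde a^{12}w_1+\tilde a^{22}w_2=0,
\end{equation}
whose coefficients are Lipschitz functions of $(y,\tilde u,D\tilde u)$. This expresses $D^2\tilde u$ linearly in terms of $Dw$. Differentiating in $y_2$ in the sense of distributions, we find that $w$ is a weak solution of the uniformly elliptic equation
\begin{equation}\label{eq:w}
\partial_1w_1+\partial_2\big(2\tilde a^{12}w_1+\tilde a^{22}w_2\big)=0\qquad\text{in }G .
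\end{equation}
Also, $w$ is continuous and of class $W^{1,2}$ across $\cF$, and it vanishes on and beyond $\cF$.

\smallskip
\textbf{2.} By Theorem \ref{B:div}(a), $w\in C^\alpha$ for some $\alpha\in(0,1)$. Caccioppoli's inequality, applied to $w$ in discs near $\cF$ and to $w$ minus a constant in the others, gives $\int_{B_t}|Dw|^2\le Ct^{2\alpha}$ for all small discs $B_t$ of radius $t$. Hence $\int_{B_t\cap G}|D^2\tilde u|^2\le Ct^{2\alpha}$, and $D\tilde u$ is $C^\alpha$ up to $\cF$ by Theorem \ref{B:morrey}. On $\cF$ we have $u-U=0$ and $\partial_r(u-U)=-r\Sigma'\ne0$. By the implicit function theorem, $\cF$ is as regular as $u$, so it is $C^{1,\alpha}$. The coefficients of \eqref{eq:w} are now $C^\alpha$, and Theorem \ref{B:div}(b) gives $w\in C^{1,\alpha}$ up to $\cF$. By \eqref{eq:tilde}, $u$ and $\cF$ are $C^{2,\alpha}$.

If $M^2\le1-b$ in $G$, then $A$ equals the matrix in \eqref{eq:hodo}, which is smooth in $(p,u,Du)$. The last argument can then be repeated to all orders, and smoothness in $G^*$ follows from the interior Schauder estimates.

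\smallskip
\textbf{3.} The coefficients of \eqref{eq:w} are Lipschitz up to $\cF$, and $w>0$ in $G$. By Hopf's lemma, $ru_{ee}=\partial_r\Phi<0$ on $\cF$, where $e=e(\theta)$. Hence $\det D^2u<0$ there by \eqref{eq:alg}. The first identity in \eqref{eq:curve} follows from $\Phi=0$ and $u=U$. Next, $x'=D^2u\,(R'e+Re')$, and differentiating $\Phi=0$ along $\cF$ gives $x'\cdot e=0$. Eliminating $R'$, we get $x'\cdot e'=R\det D^2u/u_{ee}>0$. Since $e'=-(\cos\theta,\sin\theta)$, this proves \eqref{eq:curve}.
\end{proof}

Put $\shock=Du(\cF)$. By \eqref{eq:curve}, it is the graph of an increasing function of $x_1$, with slope $\tan\theta$ at $x(\theta)$ and with negative second derivative.

\section{The Sonic Arcs and the Ellipticity of the Equation}\label{sec:sonic}

\subsection{The gradient at the vertices $p^\cO$ and $p^\cN$}

\begin{proposition}\label{prop:vertex}
As $p\to p^j$ in $G\cup W\cup\cF$, we have $\dist(Du(p),\sonic^j)\to0$. Moreover, $Du(W)=\wall$, and the endpoints of $\shock$ are $P_1$ and $P_2$.
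\end{proposition}

\begin{proof}
We proceed in four steps.

\smallskip
\textbf{1.} The components of $Du$ are bounded and monotone along $W$ and along $\cF$. Let $x^{\rm w}$ and $x^{\rm s}$ be the limits of $Du$ at $p^j$ along these two curves. Then $x^{\rm w}\in\ol\cD$ lies on $\{x_2=v\}$, and $x^{\rm s}\in S^j$ by \eqref{eq:R} and \eqref{eq:curve}. Since $u<U$ on $W$ with equality at $p^j$, we have $x^{\rm w}_1\ge U_1(p^\cN)=0$ if $j=\cN$, and $x^{\rm w}_1\le U_1(p^\cO)<-a$ if $j=\cO$. In both cases, $x^{\rm w}\in Z^j$.

\smallskip
\textbf{2.} Let $I_\theta$ be the radial segment of $\ol G$ in the direction $e(\theta)$. By \eqref{eq:R}, its length is at most $C|\theta-\theta_j|$. Let $B'$ be any open disc concentric with $B^j$ and smaller than it. At points near $p^j$ where $Du\in B'$, the number $M$ stays below a constant less than $1$, because $c\to c_j$ at $p^j$. By \eqref{eq:alg}, $|D^2u|^2\le C'|\det D^2u|$ at these points, where $C'$ depends on $B'$. Let $\lambda(\theta)$ be the length of the part of the curve $Du(I_\theta)$ that lies in $B'$. By the Cauchy--Schwarz inequality, integrating over $\theta$ near $\theta_j$,
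\[
\int\frac{\lambda(\theta)^2}{|\theta-\theta_j|}\,d\theta\le CC'\int_G|\det D^2u|\,dp=CC'|\Omega|<\infty .
\]
Hence $\lambda(\theta^k)\to0$ along some sequence $\theta^k\to\theta_j$. The curves $\Gamma_k=Du(I_{\theta^k})$ lie in $\ol\Omega$, and their endpoints tend to $x^{\rm w}$ and $x^{\rm s}$.

\smallskip
\textbf{3.} Let $\mathcal U$ be the $\eta$-neighborhood of $\sonic^j$, with $\eta>0$ small. We claim that $B'$ can be chosen so that $\mathcal U$ contains $x^{\rm w}$, $x^{\rm s}$, and $\Gamma_k$ for large $k$.

If $x^{\rm w}\in B^j$, choose $B'$ containing $x^{\rm w}$. Then $\Gamma_k$ shrinks to $x^{\rm w}$, so $x^{\rm w}=x^{\rm s}$. This point lies both on $S^j$ and on $\{x_2=v\}$. Hence $j=\cO$ and $x^{\rm w}=P$. In particular, $P\in B^\cO$ and $\sonic^\cO=\{P\}$, and the claim holds.

If $x^{\rm w}\notin B^j$, choose a concentric disc $B''\Subset B^j$ so large that it contains $[p^j,F^j]$ and that $(Z^j\cap\ol{B^j})\setminus B''\subset\mathcal U$. This is possible by \eqref{eq:foot} and because $Z^j\cap\partial B^j\subset\sonic^j$. Take $B'\Supset B''$. For large $k$, the curve $\Gamma_k$ starts outside $B'$ and has too little length in $B'$ to reach $B''$. It therefore avoids $[p^j,F^j]$ and stays in the interior of $Z^j$ relative to $\ol\cD$. By \eqref{eq:Omega}, it lies in the compact set $(Z^j\cap\ol{B^j})\setminus B''$, and the claim holds again.

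\smallskip
\textbf{4.} For large $k$ and $l$, let $E$ be the open part of $G$ between $I_{\theta^k}$ and $I_{\theta^l}$. The set $Du(E)$ is open and bounded, and its boundary lies in $Du(\partial E)\subset\mathcal U$. Since $\R^2\setminus\mathcal U$ is connected and unbounded, $Du(\ol E)\subset\mathcal U$. Letting $l\to\infty$, we see that $Du(p)\in\mathcal U$ for all $p$ near $p^j$. As $\eta$ is arbitrary, the first assertion follows. In particular, $x^{\rm w}$ and $x^{\rm s}$ belong to $\sonic^j$, so they are its endpoints.
\end{proof}

\subsection{Removal of the cutoff}

\begin{proposition}\label{prop:ell}
If $\delta$ is small, then $M^2\le1-b$ in $G\cup W\cup\cF$.
\end{proposition}

\begin{proof}
Put $E=M^2+b$. By Proposition \ref{prop:vertex} and $\sonic^j\subset\ol{B^j}$, we have $\limsup E\le1$ at both vertices. If the assertion fails, then $E$ attains a maximum greater than $1$ at some $p^*\in G\cup W\cup\cF$. Near $p^*$,
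\[
M^2>1-b,\qquad A=bI+(1-b)\,n\otimes n,\qquad n=z/|z| .
\]
Let $s=\int_0^hdh/c$ and $\kappa=(\gamma-1)/2$. Then $Ds=Mn$, $Dc=\kappa Ds$, and
\begin{equation}\label{eq:s}
D^2u=I+cD^2s+\kappa\,Ds\otimes Ds,\qquad DE=2M\,D^2s\,n+Db .
\end{equation}
The equation $A:D^2u=0$ becomes
\begin{equation}\label{eq:s2}
A:D^2s=-f,\qquad f=(1+b+\kappa M^2)/c .
\end{equation}
All constants below are independent of $\delta$. By \eqref{eq:C0} and Lemma \ref{lem:inside}, we have $1\le c\le C$ and $M\le C$. Also $b+|Db|+|D^2b|\le C\delta$.

\smallskip
\textbf{1.} Suppose that $p^*\in G\cup W$. By symmetry, it is an interior maximum point in $G^*$, and $u$ is smooth near it. Rotate the axes so that $n=(1,0)$ at $p^*$. From $DE=0$ we get $|s_{11}|+|s_{12}|\le C\delta$. Then \eqref{eq:s2} gives
\begin{equation}\label{eq:s22}
b\,|s_{22}|\ge\frac1{2c},\qquad\text{and hence}\qquad|s_{22}|\ge\frac1{C\delta} .
\end{equation}
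Differentiating \eqref{eq:s2} in the first direction, we find at $p^*$ that
\[
A:D^2s_1=-f_1-b_1s_{22}-\frac{2(1-b)}Ms_{12}^2,\qquad f_1=\frac{b_1+2\kappa Ms_{11}-\kappa Mf}c .
\]
Therefore
\[
0\ge A:D^2E=2\sum_iA[Ds_i,Ds_i]+2M\,A:D^2s_1+A:D^2b\ge2bs_{22}^2-C\delta|s_{22}|-C .
\]
By \eqref{eq:s22}, the right-hand side is at least $(1/c-C\delta)|s_{22}|-C$, which is positive for small $\delta$. This is a contradiction.

\smallskip
\textbf{2.} Suppose that $p^*=re\in\cF$, and let $\tau$ be a unit tangent to $\cF$ there. At $p^*$ we have $c=\bar c(r)$, $z\cdot e=m(r)$, and $|z|^2>(1-b)c^2$. The vector $\nu=D(U-u)=H'(r)e-z$ is normal to $\cF$ and points into $G$, and $|\nu|\le C$. The inequalities of Lemma \ref{lem:shock}(b) hold uniformly for $r_*\le r\le L$. So, for small $\delta$,
\[
z\cdot\nu=mH'-|z|^2\le-\frac1C,\qquad (n\cdot e)^2=\frac{m^2}{|z|^2}\le1-\frac1C .
\]
Thus $-n$ points into $G$, and the line spanned by $n$ makes an angle at least $1/C$ with each of $\tau$ and $e$.

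Since $p^*$ is a maximum point, $E_n\ge0$ and $E_\tau=0$. By \eqref{eq:s},
\[
D^2u\,n=(1+\kappa M^2)\,n+\frac c{2M}(DE-Db),
\]
so $u_{nn}\ge\frac12$ and $|u_{n\tau}|\le C$. Differentiating $\Phi=0$ along $\cF$ gives $u_{e\tau}=0$. As $n$ and $e$ are uniformly transversal, $|D^2u\,\tau|\le C$. Now $n^\perp$ is a linear combination of $n$ and $\tau$ with bounded coefficients, so $|D^2u[n^\perp,n^\perp]|\le C(1+u_{nn})\le Cu_{nn}$. Hence
\[
0=u_{nn}+b\,D^2u[n^\perp,n^\perp]\ge(1-C\delta)\,u_{nn}>0
\]
for small $\delta$, again a contradiction.
\end{proof}

\section{Existence of Admissible Solutions up to $\td$ -- Proof of Theorem \ref{thm}}\label{sec:proof}

Fix $\delta$ so that Lemma \ref{lem:cone} and Proposition \ref{prop:ell} hold. Then $u$ solves \eqref{eq:hodo} with $M<1$ in $G\cup W\cup\cF$, and it is smooth there by Lemma \ref{lem:reg}.

\smallskip
\textbf{1.} \emph{The domain.} By Proposition \ref{prop:vertex}, $\shock$ is an increasing graph from $P_1$ to $P_2$. The set $\sonic^\cO$ lies to its left, and $\sonic^\cN$ lies to its right. So these three sets and $\wall$ are disjoint and form a simple closed curve $\mathcal J$. Since $Du$ is open, Proposition \ref{prop:vertex} gives $\partial\Omega\subset\mathcal J$. A nonempty bounded open set whose boundary lies in a simple closed curve is the interior of that curve. Hence $\Omega$ is the interior of $\mathcal J$.

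By \eqref{eq:curve}, the slope of $\shock$ tends to $\tan\beta$ at $P_1$ and to $0$ at $P_2$. These are the slopes of $S^\cO$ and $S^\cN$, so $\Gamma$ is $C^1$. Also $|x(\theta)|\ge\Sigma(R(\theta))>1$. This proves (i) of Definition \ref{def}.

\smallskip
\textbf{2.} \emph{The potential.} The map $Du$ is a bijection from $G\cup W\cup\cF$ onto $\ol\Omega\setminus\sonic$. Let $p(x)$ be its inverse, and set $p(x)=p^j$ on $\sonic^j$. This map is continuous on $\ol\Omega$. Indeed, suppose that $x^k\to x$ and $p(x^k)\to p'\in\ol G$. If $p'$ is not a vertex, then $Du(p')=x$. If $p'=p^j$, then $x\in\sonic^j$ by Proposition \ref{prop:vertex}. In both cases, $p'=p(x)$. Since $\det D^2u\ne0$ up to $W\cup\cF$, the map $p(x)$ is smooth in $\ol\Omega\setminus\sonic$. Define
\[
\phi(x)=x\cdot p(x)-u(p(x))\ \text{ in }\ol\Omega,\qquad\phi=\phi^j\ \text{ in }\ol{\Omega^j},\qquad\phi=0\ \text{ above }\Gamma .
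\]
Then $D\phi=p(x)$ in $\Omega$, so $\phi\in C^1(\ol\Omega)\cap C^\infty(\ol\Omega\setminus\sonic)$. Since $u(p^j)=U(p^j)$, we have $(\phi,D\phi)=(\phi^j,p^j)$ on $\sonic^j$. Equation \eqref{eq:hodo} gives \eqref{eq:phi} in $\Omega$, and $\phi_{x_2}=p_2=v$ on $\wall$.

At the point $x(\theta)$ of $\shock$, the unit normal is $e(\theta)$, and
\[
\phi=\Phi=0,\qquad h=H(R),\qquad x\cdot e=\Sigma(R),\qquad (x-D\phi)\cdot e=m(R).
\]
By \eqref{eq:RH}, the Rankine--Hugoniot conditions hold with $\rho>1$. This proves (ii). Property (iii) is Proposition \ref{prop:ell}, property (iv) is contained in \eqref{eq:Omega}, and property (v) holds because $D\phi\in T$.

\smallskip
\textbf{3.} \emph{The weak formulation and the asymptotics.} The field $\rho\,(D\phi-x)$ is smooth, with divergence $-2\rho$, in each of $\Omega$, $\Omega^\cO$, $\Omega^\cN$, and the region above $\Gamma$. It is continuous up to their boundaries, which are piecewise $C^1$. Its normal component is continuous across $\Gamma$ and $\sonic$, and vanishes on $\partial\Lambda$. The divergence theorem gives (i) of Problem \ref{prob}. Condition (ii) holds because $\phi=0$ outside $\ol\cD$. Finally, $\Gamma$ is tangent to $S^\cO$ at $P$, and $D\phi\to p^\cO$ as $x\to P$ from below $\Gamma$. This gives (iii).

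Thus $\phi$ is an admissible solution. The remaining assertions of Theorem \ref{thm} are contained in Lemmas \ref{lem:inside} and \ref{lem:reg}. \qed

\appendix

\section{The Shock Relations for Potential Flow}\label{app:shock}

\begin{proof}[Proof of Lemma {\rm\ref{lem:shock}}]
For $\rho>1$, relations \eqref{eq:RH} give
\[
m^2=\frac{2H}{\rho^2-1},\qquad \Sigma=\rho m,\qquad r=(\rho-1)m,\qquad r\Sigma=H+\tfrac12r^2 .
\]
Put $t=\ln\rho$ and $\mu=m^2/\bar c^{\,2}$. Then
\[
\rho\mu=\frac1{\sinh t}\int_0^t\exp\big(-(\gamma-1)t'\big)\,dt' .
\]
The integral is concave in $t$ and $\sinh t$ is strictly convex, and both vanish at $0$ with slope $1$. So $\rho\mu$ decreases strictly from $1$, and hence so does $\mu$. In particular, $m<\bar c$, and $\Sigma\to1$ as $\rho\to1$. Using $dH/dt=\bar c^{\,2}$, we compute
\[
\frac{d\ln r}{dt}=\frac{1+\rho\mu}{\mu(\rho^2-1)},\qquad \frac{d\ln\Sigma}{dt}=\frac{1-\mu}{\mu(\rho^2-1)} .
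\]
Since $r^2=2H(\rho-1)/(\rho+1)$ ranges over $(0,\infty)$, we can use $r$ as the parameter. Then
\[
\frac{r\Sigma'}\Sigma=\frac{1-\mu}{1+\rho\mu}\in(0,1),\qquad \frac{mH'}{\bar c^{\,2}}=\frac{\mu+\rho\mu}{1+\rho\mu}\in(0,1),
\]
which proves (a) and (b). The first of these ratios increases with $r$. Hence $(r\Sigma)'=\Sigma\,(1+r\Sigma'/\Sigma)$ is positive and strictly increasing, and (c) follows.
\end{proof}

Since the steady shock polar is the curve $\{U(p)=P\cdot p\}$, part (c) contains its convexity, which was proved by Elling \cite{Sonic} for $\gamma>1$.

\section{Linear Elliptic Equations in Two Variables}\label{app:elliptic}

Let $\mathsf a$ and $N$ be symmetric $2\times2$ matrices with $\mathsf a>0$ and $\mathsf a:N=0$. Diagonalizing $\mathsf a$, one checks that
\begin{equation}\label{eq:alg}
\tr(N\mathsf aN)=-\tr\mathsf a\,\det N .
\end{equation}
So $\det N<0$ unless $N=0$. Moreover, $\tr\mathsf a\,|\det N|$ is at least $\lambda|N|^2$ if $\mathsf a\ge\lambda I$, and at least $\lambda|Np|^2$ if $\mathsf a\ge\lambda\,p\otimes p$.

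Besides the maximum principle, Hopf's lemma, and the Schauder estimates, we use the following classical results. All domains are planar.

\begin{theorem}[{\cite[\S6.3, in particular Theorem 6.13, and Theorem 12.4]{GT}}]\label{B:dir}
Let $E$ be a bounded convex domain, and let $a^{ik}$ be locally $C^{\alpha'}$ in $E$, with $\lambda I\le(a^{ik})\le\lambda^{-1}I$. For continuous boundary data, the Dirichlet problem for $a^{ik}w_{ik}=0$ has a unique solution in $C(\ol E)\cap C^{2,\alpha'}_{\rm loc}(E)$. Its modulus of continuity at $\partial E$ depends only on $\lambda$, $E$, and the data. Moreover, there is $\alpha=\alpha(\lambda)\in(0,1)$ such that every bounded $C^2$ solution satisfies
\[
\|w\|_{C^{1,\alpha}(K)}\le C(\lambda,K,E)\sup_E|w|\qquad\text{for }K\Subset E .
\]
\end{theorem}

\begin{theorem}[Hartman--Wintner \cite{HW}, Bers \cite{Bers}; see also {\cite[Chapter 7]{Schulz}}]\label{B:HW}
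Let $(a^{ik})$ be positive definite and locally Lipschitz in a domain, and let $w$ be a $C^2$ solution of $a^{ik}w_{ik}=0$ that is not affine. At each point $p^*$, there is a nonzero homogeneous polynomial $Q$ of degree $d\ge2$ such that $a^{ik}(p^*)Q_{ik}=0$ and
\[
Dw(p)=Dw(p^*)+DQ(p-p^*)+o(|p-p^*|^{d-1}).
\]
In suitable linear coordinates $y$, we have $Q={\rm Re}\,(y_1+{\rm i}y_2)^d$. In particular, $p^*$ is an isolated zero of $Dw-Dw(p^*)$, of index $1-d$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 8.29, Corollary 8.36, and \S6.4]{GT}}]\label{B:div}
Let $w\in W^{1,2}(E)$ be a weak solution of $\partial_i(a^{ik}w_k)=0$, where the coefficients are bounded, measurable, and uniformly elliptic, but not necessarily symmetric. Suppose that $w=0$ on a relatively open part $S$ of $\partial E$.
\begin{itemize}
\item[(a)] If $S$ is Lipschitz, then $w$ is locally H\"older continuous in $E\cup S$.
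\item[(b)] If $l\ge1$, $S$ is $C^{l,\alpha}$, and $a^{ik}\in C^{l-1,\alpha}(E\cup S)$, then $w\in C^{l,\alpha}_{\rm loc}(E\cup S)$.
\end{itemize}
\end{theorem}

\begin{theorem}[Morrey; {\cite[Theorem 7.19]{GT}}]\label{B:morrey}
Let $S$ be a relatively open Lipschitz part of $\partial E$, and let $w\in W^{1,2}(E)$ satisfy $\int_{B_t\cap E}|Dw|^2\le Ct^{2\alpha}$ for all discs $B_t$ of radius $t$. Then $w\in C^\alpha_{\rm loc}(E\cup S)$.
\end{theorem}

The statement in \cite{GT} is the interior one. The version up to $S$ follows from it by a bi-Lipschitz flattening of $S$ and even reflection.

\end{document}
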